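\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}

\title{An almost tight bound for unions of fat polytopes in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the union of $n$ fat convex polytopes in $\R^d$, each with a bounded
number of facets. We prove that it has $O(n^{d-1}\log^2 n)$ vertices and
$O(n^{d-1}\log n)$ holes, whatever the sizes and orientations of the polytopes.
Both bounds are tight up to the logarithms, already for congruent cubes.
\end{abstract}

\section{Introduction}
Unions of many simple convex bodies occur in motion planning and in the
analysis of geometric algorithms \cite{Survey}. The relevant quantity there is
the number of faces on the boundary of the union. For $n$ polytopes of bounded
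complexity in $\R^d$ this number is $O(n^d)$, and a grid of thin plates attains
that order. A long-standing problem is whether the exponent drops by one when
thin bodies are excluded.

In the plane it does. Fat triangles determine $O(n)$ holes \cite{MPSSW}, and
their union has $O(n\log^* n)$ vertices \cite{ABES}. In dimension three, Pach,
Safruti and Sharir \cite{PSS} obtained $O(n^{2+\varepsilon})$ for fat wedges and
for congruent cubes, and Ezra and Sharir \cite{ES} extended this to fat
tetrahedra of arbitrary sizes. Beyond dimension three there are results for
axis-parallel cubes \cite{BSTY}, and for round bodies in $\R^4$ \cite{AEKS}. For
$d\geq4$ we know of no earlier bound below $O(n^d)$ for fat polytopes, even for
congruent cubes in arbitrary orientations. This paper settles the problem for
polytopes in every dimension.

We fix integers $d\geq 3$ and $c$. The word \emph{polyhedron}, applied to a
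member of a family $K_1,\ldots,K_n$, means a $d$-dimensional convex polyhedron in
$\R^d$ with at most $c$ facets. Let $U=K_1\cup\cdots\cup K_n$. A \emph{hole} is a
connected component of $\R^d\setminus U$. A \emph{face} of $U$ is a maximal
connected subset of $\partial U$ whose points all lie on the same facets. A
\emph{vertex} is a point of $\partial U$ at which the normals of these facets
span $\R^d$. Following Fukuda and Weibel \cite{FW}, we call a Minkowski sum
\emph{exact} if dimensions add up in it. The family is in \emph{general
position} if, at every point, the normal cones of the polyhedra containing that
point have an exact sum.

Two facets of a polyhedron, with outer normals $a$ and $a'$, bound a wedge whose
angle is the angle between $a$ and $-a'$. We say the polyhedron is
\emph{$\theta$-wide} if this angle is at least $\theta>0$ for any two facets.
For a simplex, this means that all dihedral angles are at least $\theta$. Here
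is the main theorem.

\begin{thm}\label{mainthm}
The union of $n$ $\theta$-wide polyhedra has $O(n^{d-1}\log^2 n)$ vertices and
$O(n^{d-1}\log n)$ holes. In general position, it has $O(n^{d-1}\log^2 n)$ faces
of all dimensions.
\end{thm}

A cube is not wide, since it has parallel facets. The theorem nevertheless
extends to the usual notion of fatness. A bounded polyhedron is
\emph{$\rho$-fat} if its diameter is at most $\rho$ times its inradius.

\begin{thm}\label{fatthm}
The bounds of Theorem~\ref{mainthm} hold for $n$ $\rho$-fat polyhedra. There are
$n$ congruent cubes whose union has $\Omega(n^{d-1})$ vertices and holes.
\end{thm}

Implied constants depend only on $d$, $c$ and the parameter ($\theta$, $\rho$ or
$\kappa$) of the statement. For $d=3$, these theorems replace the factor
$n^\varepsilon$ of \cite{ES,PSS} by $\log^2n$. The bound on the number of facets
cannot be dropped, since $n$ translates of one convex body in $\R^3$ can have
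$\Theta(n^3)$ holes \cite{ACDG}. We do not treat curved bodies of bounded
algebraic complexity.

The method shares one idea with the proof of the linear equation for Minkowski sums in
\cite{FW}. There, faces with an exact decomposition are products, products
contribute nothing to a certain alternating sum, and Euler's relation turns this
local fact into a global one. In our setting, consider a point where each
polyhedron shows at most one facet. Near it, every stratum of the complement is
a product of lines and half-lines, and such a point creates no homology in
positive degree. The topology of the strata is therefore governed by only
$O(n^{d-1})$ other points, and Euler's relation carries bounds from one stratum
to the next. As we need inequalities, we keep individual Betti numbers in place
of their alternating sum.

This leaves one configuration to count. We say a family is \emph{generic} if
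facet hyperplanes with a common point always have linearly independent normals.
A \emph{block} of a generic family is a nonempty bounded intersection of $d$ of
the polyhedra which meets no other polyhedron, and in which no point lies on two
facets of the same polyhedron.

\begin{thm}\label{redthm}
Suppose that in a generic family of $n$ polyhedra, every subfamily with $m$
members has at most $\kappa m^{d-1}$ blocks. Then the union has
$O(n^{d-1}\log^2 n)$ vertices and $O(n^{d-1}\log n)$ holes.
\end{thm}

The angles are used only in the following statement.

\begin{thm}\label{blockthm}
A generic family of $n$ $\theta$-wide polyhedra has $O(n^{d-1})$ blocks.
\end{thm}

Blocks play the role of the special cubes of \cite{PSS}, where a reduction of
this kind is made for $d=3$ at the cost of a factor $n^\varepsilon$. The
separation of inner from outer features, and the recurrence obtained by deleting
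one body, go back to the work on zones and single cells by Aronov, Pellegrini
and Sharir \cite{APS,AS}. Our cohomology groups replace their popular faces.

\section{Local cones}\label{cones}
In this section and in Section~\ref{red}, the family is generic. We fix a
simplex $\Pi$ whose interior contains all vertices of $U$ and meets all holes,
and such that the family stays generic when $\Pi$ is added. In these two
sections the facets of $\Pi$ also count as facets. We write $K^\circ$ for the
interior of $K$. Homology and cohomology have coefficients in $\mathbb{Z}/2$,
and $b_k$ denotes the $k$th Betti number.

A \emph{node} is a point of $\Pi$ lying on $d$ facets. It is \emph{inner} if
these belong to $d$ different polyhedra $K_i$, and \emph{outer} otherwise. An
outer node is determined by facets of $\Pi$ and of at most $d-1$ polyhedra, so
there are $O(n^{d-1})$ of them. We write $u(Y)$ for the number of outer nodes in
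a set $Y$.

Let $S$ be a set of $r$ facets taken from $r$ different polyhedra $K_i$, and let
$I$ be a set of $s$ indices of other polyhedra, where $r+s\leq d$. We define
$$
P(S,I)=\Pi\cap\bigcap_{f\in S}f\cap\bigcap_{i\in I}K_i,
$$
$$
X(S,I)=P(S,I)\setminus\bigcup_{k\notin I}K_k^\circ,\qquad
Z(S,I)=X(S,I)\cap\bigcap_{i\in I}K_i^\circ.
$$
The connected components of $X(S,I)$ are the \emph{cells} of $(S,I)$, and their
\emph{type} is $(r,s)$. A cell is always considered together with its pair
$(S,I)$.

If $z\in X(S,I)$, then $S$ consists of facets through $z$, and $I$ lies between
$\{k:z\in K_k^\circ\}$ and $\{k:z\in K_k\}$. So a point belongs to at most $4^d$
cells, and
\begin{equation}\label{eq:outer}
\sum_{R\text{ cell}}u(R)=O(n^{d-1}).
\end{equation}

Let $G$ be a face of the polytope $P(S,I)$, possibly $P(S,I)$ itself, and let
$z\in X(S,I)\cap G$. The affine functions defining the facets through $z$ are
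part of a coordinate system. Near $z$, the set $X(S,I)\cap G$ agrees with a cone
$\Lambda_z$ with apex $z$, given by sign conditions on these coordinates. This
\emph{local cone} is a product of a linear space, of orthants, and of closures
of complements of orthants. We will use three consequences.
\begin{enumerate}
\item[(L1)] If $z$ is not a node, then $\Lambda_z$ is invariant under
translation along the intersection of the hyperplanes of the facets through $z$,
which has positive dimension.
\item[(L2)] If no $K_i$ has two facets through $z$, then $\Lambda_z$ is convex.
In all cases it is a union of $O(1)$ closed convex cones.
\item[(L3)] $X(S,I)$ is a compact topological manifold of dimension $d-r$, or is
empty. Its boundary consists of its points which lie on a facet not in $S$.
\end{enumerate}
The last one holds because an orthant and the closure of its complement are both
homeomorphic to a half-space.

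\section{Maximality}\label{max}
We check that it is enough to count vertices and holes, and to do so for generic
families.

\begin{lem}\label{lem:perturb}
Any family of $n$ polyhedra can be made generic by small translations of the
facet hyperplanes, in such a way that the number of holes does not decrease and
the number of vertices decreases by at most $O(n^{d-1})$.
\end{lem}
\begin{proof}
Move every facet hyperplane outwards by a small generic amount. Hyperplanes with
dependent normals then have no common point. The complement of $U$ shrinks, but
a point chosen in each hole stays in it. So the number of holes does not
decrease.

Let $z$ be a vertex of $U$. If two facets of one polyhedron contain $z$, their
normals are independent, and extend to a basis by other normals at $z$. Then $z$
is determined by facets of at most $d-1$ polyhedra, and there are $O(n^{d-1})$
such vertices.

Otherwise, the complement of $U$ agrees near $z$ with a nonempty open convex
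cone containing no line. After the translations it agrees, in a fixed small ball
around $z$, with the interior of a full-dimensional convex polyhedron containing
no line. This polyhedron has a vertex, and its vertices tend to $z$ as the
translations tend to zero. Hence the new union has a vertex close to $z$.
\end{proof}

\begin{lem}\label{lem:faces}
If the family is in general position and $U$ has $v$ vertices, then $U$ has
$O(v+n^{d-1})$ faces.
\end{lem}
\begin{proof}
Take a simplex $\Sigma$ whose interior meets every face of $U$. To a face $F$ we
assign an extreme point $z$ of the convex hull of the closure of $F\cap\Sigma$.
The normals of the facets through $z$, including those of $\Sigma$, span $\R^d$,
since otherwise $F\cap\Sigma$ would be invariant along a line near $z$. So $z$
is a vertex of $U$, or one of $O(n^{d-1})$ points of $\partial\Sigma$.

By general position, at most $d$ polyhedra have $z$ on their boundary. The
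hyperplanes of their facets through $z$ cut a small ball around $z$ into $O(1)$
relatively open convex sets. Each of these lies in one face of $U$ or misses
$\partial U$. Thus $z$ is assigned to $O(1)$ faces.
\end{proof}

\section{Reduction to blocks}\label{red}
This section proves Theorem~\ref{redthm}. The first lemma makes precise in what
sense inner nodes do not contribute to the topology.

\begin{lem}\label{lem:sweep}
Let $R$ be a cell of $(S,I)$ and $G$ a face of $P(S,I)$. Then
$$
\sum_{k\geq1}b_k(R\cap G)=O(u(R)),\qquad b_0(R\cap G)\leq 1+O(u(R)).
$$
\end{lem}
\begin{proof}
The facet hyperplanes subdivide $\Pi$ into a polytopal complex, and $Y=R\cap G$
is a subcomplex. Let $\varphi$ be a generic linear function. By the Morse lemma
for polytopal complexes (see \cite{BB}), the homotopy type of
$Y\cap\{\varphi\leq t\}$ changes only when $t$ passes a vertex $z$ of the
complex. It then changes by the attachment of a cone over a space homotopy
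equivalent to
$$
L_z=\Lambda_z\cap\{\varphi<\varphi(z)\}.
$$
If $z$ is not a node, $L_z$ is contractible by (L1). If $z$ is an inner node,
$L_z$ is convex by (L2), so either nothing changes, or $z$ is a local minimum
and a new component appears. If $z$ is an outer node, $L_z$ has bounded Betti
numbers by (L2), so those of the sublevel set change by $O(1)$. This proves the
first bound.

Apply the same sweep to $Y=R$. Each local minimum creates a component,
components merge only at outer nodes, and one component is left at the end. So
every generic $\varphi$ has at most $1+O(u(R))$ local minima on $R$.

Now take a linear function whose set of minima on $P(S,I)$ is $G$. Choose
$\varphi$ so close to it that $\varphi$ increases along every edge of the
subdivision of $P(S,I)$ which leaves $G$. The lowest point of each component of
$R\cap G$ is then a local minimum on $R$. The second bound follows.
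\end{proof}

For a cell $R$ of $(S,I)$, of type $(r,s)$, we put
$$
\partial_IR=R\cap\bigcup_{i\in I}\partial K_i,\qquad
\beta(R)=\dim H^s(R,\partial_IR).
$$
Let $B_{r,s}$ be the sum of $\beta(R)$ over the cells of type $(r,s)$. In terms
of cohomology with compact supports,
$$
B_{r,s}=\sum_{|S|=r,\ |I|=s}\dim H^s_c(Z(S,I)).
$$
Note that $B_{r,0}$ is the number of cells of type $(r,0)$. We call a cell
\emph{pure} if $u(R)=0$, and \emph{essential} if it is pure and $\beta(R)>0$.
Let $E_{r,s}$ be the number of essential cells of type $(r,s)$.

The set $\partial_IR$ is a union of $O(1)$ sets $R\cap G$, whose intersections
have the same form. By Lemma~\ref{lem:sweep}, the Mayer--Vietoris sequence and
the sequence of the pair, $\beta(R)=O(1+u(R))$. With (\ref{eq:outer}) this gives
\begin{equation}\label{eq:BE}
B_{r,s}=O(E_{r,s}+n^{d-1}).
\end{equation}

Pure cells have a simple description. Let $N(R)$ be the simplicial complex whose
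faces are the sets of facets of the polyhedra $K_i$, $i\in I$, having a common
point in $R$. For $s=0$ it consists of the empty set alone.

\begin{lem}\label{lem:pure}
A pure cell $R$ of type $(r,s)$ is a convex polytope, and none of its points
lies on two facets of one polyhedron. It is essential if and only if $N(R)$
carries a nonzero reduced $(s-1)$-cycle. An essential cell of type $(0,d)$ is a
block.
\end{lem}
\begin{proof}
Suppose two facets $f,f'$ of one polyhedron meet in $R$. By (L1), an extreme
point of the convex hull of $R\cap f\cap f'$ is a node. It is outer, which is a
contradiction. By (L2), $R$ is then locally convex. A closed, connected and
locally convex set is convex, by the Tietze--Nakajima theorem.

The nerve theorem now gives
$$
H^s(R,\partial_IR)\cong\tilde H^{s-1}(\partial_IR)\cong\tilde H^{s-1}(N(R)).
$$
A face of $N(R)$ contains at most one facet of each $K_i$, so $N(R)$ has
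dimension at most $s-1$. No nonzero $(s-1)$-cycle is therefore a boundary, which
proves the criterion.

Finally let $R$ be essential of type $(0,d)$. The subcomplex $\partial_IR$ of
the sphere $\partial R$ has cohomology in degree $d-1$, so it is the whole
sphere. The convex body $R$ thus lies in $\bigcap_{i\in I}K_i$ and has its
boundary in the boundary of that set, so the two are equal. If $R$ met another
polyhedron $K_k$, it would meet $K_k^\circ$ by genericity, which the definition
of a cell excludes.
\end{proof}

We relate the numbers $B_{r,s}$ in two ways. The first lowers $r$, and its main
case rests on Euler's relation.

\begin{lem}\label{lem:euler}
Suppose that $(r,s)=(1,d-1)$, or that $r\geq2$ and $r+s=d-1$. Then
$$
B_{r,s}=O(B_{r-1,s}+n^{d-1}).
$$
\end{lem}
\begin{proof}
Let $R$ be any cell of a pair $(S,I)$, and let $T$ consist of one facet of each
$K_i$, $i\in I$. We have $X(S,I)\cap\bigcap T=X(S\cup T,\emptyset)$. So the
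components of $R\cap\bigcap T$ are cells of $(S\cup T,\emptyset)$, and we call
them \emph{corners} of $R$. By Lemma~\ref{lem:sweep}, $R$ has $O(1+u(R))$
corners. Conversely, a cell is a corner of $O(1)$ cells, since the choice of $T$
among its facets determines $S$, $I$ and $R$.

Let $\mathcal M$ be the set of corners of those cells of type $(r-1,s)$ which
are essential or not pure. By (\ref{eq:outer}),
$$
|\mathcal M|=O(B_{r-1,s}+n^{d-1}).
$$

Now let $R$ be an essential cell of $(S,I)$, of type $(r,s)$. By
Lemma~\ref{lem:pure}, $N(R)$ has a face $T$ with $s$ elements. We select the
corner $e=R\cap\bigcap T$. For $f\in S$, let $R'$ be the cell of
$(S\setminus\{f\},I)$ containing $R$. If $R'$ is pure, then it is essential,
because $N(R)\subseteq N(R')$. In either case:
\begin{quote}
for every $f\in S$, the cell of $((S\cup T)\setminus\{f\},\emptyset)$ containing
$e$ belongs to $\mathcal M$.
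\end{quote}
By (\ref{eq:BE}), it remains to show that there are $O(|\mathcal M|+n^{d-1})$
selected corners.

If $(r,s)=(1,d-1)$, the members of $\mathcal M$ are segments, and $e$ is an
endpoint of one of them by (L3). So there are at most $2|\mathcal M|$ selected
corners.

In the other case $e$ is a segment, and the members of $\mathcal M$ are
connected planar polygonal regions. The reflex angles of such a region $g$ are
at outer nodes. Cutting along the bisector of each reflex angle in turn, up to
the boundary or an earlier cut, divides $g$ into at most $1+u(g)$ convex
\emph{pieces}. There are $O(|\mathcal M|+n^{d-1})$ pieces in all.

For each selected $e$, choose distinct $f,f'\in S$, and put
$S_0=(S\cup T)\setminus\{f,f'\}$. We count the segments $e$ with a given $S_0$.
By (L3), $Y=X(S_0,\emptyset)$ is a compact $3$-manifold. Its boundary contains
all cells of pairs $(S_0\cup\{h\},\emptyset)$, and these cells have disjoint
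relative interiors. Mark an interior point in each piece of those which belong
to $\mathcal M$. The midpoint of $e$ lies on a piece contained in $f$ and on a
piece contained in $f'$. Join their marked points through this midpoint by two
straight segments. We obtain a graph embedded in the closed surface
$\partial Y$, with one arc for each $e$.

This graph is simple. Indeed, a piece in $f$ and a piece in $f'$ intersect in a
convex subset of $X(S_0\cup\{f,f'\},\emptyset)$, which meets only one cell of
that pair. By Euler's relation, a simple graph on $v$ points embedded in
$\partial Y$ has at most $3v+3b_1(\partial Y)$ arcs. From the exact sequence
$H_2(Y,\partial Y)\to H_1(\partial Y)\to H_1(Y)$ and the duality
$H_2(Y,\partial Y)\cong H^1(Y)$, we get $b_1(\partial Y)\leq2b_1(Y)$. This is
$O(u(Y))$ by Lemma~\ref{lem:sweep}.

We sum over $S_0$. Each piece occurs for $d-2$ sets $S_0$, and the numbers
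$u(Y)$ add up to $O(n^{d-1})$ by (\ref{eq:outer}).
\end{proof}

The second relation raises $s$. We denote by $B_{r,s}(m)$ the maximum of
$B_{r,s}$ over the subfamilies with $m$ members, $\Pi$ being kept fixed. All the
bounds above apply to these subfamilies, with $m$ in place of $n$.

\begin{lem}\label{lem:delete}
Let $q=r+s\leq d-1$, and suppose $B_{r,s+1}(m)=O(m^{d-1}\log^am)$ with $a\geq0$.
Then $B_{r,s}(m)$ is $O(m^{d-1}\log^am)$ if $q<d-1$, and
$O(m^{d-1}\log^{a+1}m)$ if $q=d-1$.
\end{lem}
\begin{proof}
Take a subfamily with $m>q$ members and a pair $(S,I)$ of type $(r,s)$. Let
$K_k$ be one of the $m-q$ members not involved in the pair, and let $Z_k$ be the
set $Z(S,I)$ formed after deleting $K_k$. Then $Z_k$ is the disjoint union of
its open subset $Z(S,I\cup\{k\})$ and its closed subset $Z(S,I)$. So there is an
exact sequence
$$
H^s_c(Z_k)\longrightarrow H^s_c(Z(S,I))\longrightarrow
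H^{s+1}_c(Z(S,I\cup\{k\})).
$$
The middle dimension is at most the sum of the other two. Summing over $S$, $I$
and $k$, we find
$$
(m-q)B_{r,s}(m)\leq mB_{r,s}(m-1)+(s+1)B_{r,s+1}(m).
$$
We divide by $(m-q)\binom mq=m\binom{m-1}q$ and obtain
$$
\frac{B_{r,s}(m)}{\binom mq}\leq\frac{B_{r,s}(m-1)}{\binom{m-1}q}
+O(m^{d-2-q}\log^am).
$$
Since $B_{r,s}(m)=O(1)$ for $m\leq d$, the result follows by summation.
\end{proof}

The two relations combine as follows.
\begin{quote}
\textbf{Theorem~\ref{redthm}}~
\emph{Suppose that in a generic family of $n$ polyhedra, every subfamily with
$m$ members has at most $\kappa m^{d-1}$ blocks. Then the union has
$O(n^{d-1}\log^2 n)$ vertices and $O(n^{d-1}\log n)$ holes.}
\end{quote}
\begin{proof}
By (\ref{eq:BE}) and Lemma~\ref{lem:pure}, $B_{0,d}(m)=O(m^{d-1})$.
Lemma~\ref{lem:delete} gives $B_{0,s}(m)=O(m^{d-1}\log m)$, first for $s=d-1$
and then for all smaller $s$. By (L3), each cell of type $(0,0)$ has a connected
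interior, and these interiors make up $\Pi^\circ\setminus U$. So there are at
most $B_{0,0}$ holes.

Lemma~\ref{lem:euler} gives $B_{1,d-1}(m)=O(m^{d-1}\log m)$. We claim that
$$
B_{r,d-1-r}(m)=O(m^{d-1}\log^2m)\qquad\text{for }r=1,\ldots,d-1.
$$
For $r=1$ this is Lemma~\ref{lem:delete} with $q=d-1$. Let $r\geq2$, and assume
the bound for $B_{r-1,d-r}$. Lemma~\ref{lem:delete} with $q=d-2$ passes it to
$B_{r-1,d-1-r}$ without a further logarithm, and Lemma~\ref{lem:euler} passes it
to $B_{r,d-1-r}$.

A vertex of $U$ is an outer node, or an endpoint of one of the $B_{d-1,0}$
segments of type $(d-1,0)$. The claim for $r=d-1$ completes the proof.
\end{proof}

\section{Proof of the main theorem}\label{proof}
We now count blocks. We first show that almost all of them are combinatorial
cubes. We then find in each cube a plane section which is far from being a
trapezoid, and count these sections plane by plane.

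Distinct blocks are disjoint. By genericity, a block is a simple $d$-polytope,
and each of its vertices lies on exactly one facet of each of its $d$ polyhedra.

\begin{lem}\label{lem:cube}
All but $O(n^{d-1})$ blocks are combinatorial cubes in which each of the $d$
polyhedra supplies one pair of opposite facets.
\end{lem}
\begin{proof}
A $2$-face of a block lies on a set $S$ of $d-2$ facets, and its edges alternate
between the two remaining polyhedra $K_i$ and $K_j$. If it is not a
quadrilateral, it has edges on three facets $f,f',f''$ of $K_i$, that is, on
three sides of the convex polygonal region $K_i\cap\bigcap S$. There are
$O(n^{d-1})$ choices of $(S,f,f',f'')$. Each occurs for at most two blocks,
since three disjoint polygons with edges on the same three sides would give a
plane embedding of the complete bipartite graph $K_{3,3}$.

Suppose all $2$-faces of a block are quadrilaterals. Let $\tau_i$ be the
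involution which moves each vertex along the edge leaving its facet of $K_i$.
These involutions commute, and the graph of the block is connected. So every
vertex is obtained from a fixed vertex $v$ by applying a subset of them. As
$\tau_j$ preserves the facet of $K_i$ for $j\ne i$, that facet is the one at
$\tau_iv$ if the subset contains $\tau_i$, and the one at $v$ otherwise. These
are the incidences of a cube.
\end{proof}

A matrix whose principal minors all equal $1$ becomes triangular after a
simultaneous permutation of rows and columns. This fact is known from the study
of Bott towers \cite{MP}. The next lemma is a stable version of it.

\begin{lem}\label{lem:minors}
For every $\gamma\in(0,\pi/2]$ there is $\varepsilon>0$ with the following
property. Let $v_k,w_k\in\R^d$ form an angle of at least $\gamma$, for
$k=1,\ldots,d$. For $J\subseteq\{1,\ldots,d\}$, let $D_J$ be the determinant
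whose $k$th row is $w_k$ if $k\in J$ and $v_k$ otherwise. If all $D_J$ are
nonzero and of the same sign, then there are $J$ and distinct $i,j\notin J$ with
$$
\left|\log\frac{D_J\,D_{J\cup\{i,j\}}}{D_{J\cup\{i\}}\,D_{J\cup\{j\}}}\right|
\geq\varepsilon.
$$
\end{lem}
\begin{proof}
The ratios do not change when the vectors are multiplied by positive numbers. We
may thus assume $|v_k|=1$ and $D_{\{k\}}=D_\emptyset$. Then
$w_k=v_k+\sum_lA_{kl}v_l$ for a matrix $A$ with zero diagonal. Writing $A_J$ for
its principal submatrices, we have
\begin{equation}\label{eq:minors}
D_J/D_\emptyset=\sum_{J'\subseteq J}\det A_{J'}.
\end{equation}
For a directed cycle $C$ on some of the indices, let $A(C)$ be the product of
the entries $A_{kl}$ along its arcs. Since $|w_k-v_k|\geq\sin\gamma$, every row
of $A$ has an entry of absolute value at least $(\sin\gamma)/d$. Following such
entries, we find a cycle with
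\begin{equation}\label{eq:cycle}
|A(C)|\geq((\sin\gamma)/d)^d.
\end{equation}

Suppose the lemma is false, and take a sequence of examples in which all the
ratios tend to $1$. By induction on $|J|$, we get $D_J/D_\emptyset\to1$. By
(\ref{eq:minors}), $\det A_J\to0$ for every nonempty $J$. We show by induction
on the length $m$ of a cycle $C$ that $A(C)\to0$, contradicting
(\ref{eq:cycle}). The case $m=1$ is trivial.

Assume the claim fails for a cycle on a set $J$ of $m$ indices. Along a
subsequence, one cycle $C$ maximizes $|A(C)|$ among the $m$-cycles on $J$, and
$|A(C)|$ is bounded away from zero. Let $C'$ be another $m$-cycle on $J$. An arc
of $C'$ not in $C$, together with a path of $C$, forms a cycle of length less
than $m$. The remaining arcs of $C$ and $C'$, counted with multiplicity, enter
and leave each index equally often. They therefore split into cycles, and at
most one of these has length $m$, because fewer than $2m$ arcs remain. By
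induction,
$$
|A(C)A(C')|\leq o(1)\max(1,|A(C)|),
$$
so $A(C')\to0$. The terms of $\det A_J$ which are not $m$-cycles are products of
shorter cycles, and also tend to zero. Hence $\det A_J=\pm A(C)+o(1)$, which
contradicts $\det A_J\to0$.
\end{proof}

For each pair of facets of one polyhedron, taken in a fixed order, let $\lambda$
and $\lambda'$ be the signed distances to their hyperplanes, positive inside. We
put
$$
x=(\lambda+\lambda')/2,\qquad y=(\lambda-\lambda')/2,
$$
and call $W=\{|y|\leq x\}$ a \emph{wedge} of the family. There are $O(n)$
wedges. If $W$ has angle $\omega\in[\theta,\pi)$, the gradients $\nabla x$ and
$\nabla y$ are orthogonal, of lengths $\sin(\omega/2)$ and $\cos(\omega/2)$. So
the angle between $\nabla y-\frac12\nabla x$ and $\nabla y+\frac12\nabla x$ is
\begin{equation}\label{eq:angle}
2\arctan\left(\tfrac12\tan(\omega/2)\right)\geq\theta/2.
\end{equation}

A \emph{test plane} is a two-dimensional plane defined by choosing $d-2$ wedges
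and one of the equations $y=\pm x/2$ for each. There are $O(n^{d-2})$ test
planes. Suppose the functions $x,y$ of a wedge $W$ are affine coordinates on a
test plane $H$. The \emph{apex} of $W$ in $H$ is the point where $x=y=0$. The
\emph{shape} of $W$ in $H$ is the Euclidean metric $dx^2+dy^2$ on $H$, taken up
to scale.

We measure the distance between two shapes by the logarithm of the ratio of the
two eigenvalues of one with respect to the other. This makes the set of shapes a
hyperbolic plane. All we use is that a ball of bounded radius contains a bounded
number of shapes at mutual distances at least $1$.

\begin{lem}\label{lem:disc}
Let the polyhedra be $\theta$-wide, and let $R$ be a block which is a cube as in
Lemma~\ref{lem:cube}. There are a test plane $H$, a Euclidean metric on $H$, and
two wedges with distinct apices $p,p'$ in $H$, such that:
\begin{enumerate}
\item[(i)] the shapes of both wedges are at distance $O(1)$ from this metric;
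\item[(ii)] in this metric, $R\cap H$ contains a disc of radius
$\Omega(|p-p'|)$ whose center is at distance $O(|p-p'|)$ from $p$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $W_k=\{|y_k|\leq x_k\}$, $k=1,\ldots,d$, be the wedges given by the opposite
facets of $R$. For $t\in[-1,1]^d$, consider the system $y_k=t_kx_k$,
$k=1,\ldots,d$, and its determinant
$$
\Delta(t)=\det(\nabla y_k-t_k\nabla x_k)_{k=1,\ldots,d},
$$
which is affine in each $t_k$. For $t\in\{-1,1\}^d$, the solution $z(t)$ is a
vertex of $R$. The $k$th row equals $\nabla\lambda_k$ for $t_k=-1$ and
$-\nabla\lambda_k'$ for $t_k=1$. Both are positive on an edge of $R$ directed
from $\lambda_k=0$ to $\lambda'_k=0$, while the other rows vanish on it. So
$\Delta$ has the same sign at all points of $\{-1,1\}^d$, and hence on all of
$[-1,1]^d$.

In particular the solution $z(t)$ always exists and is unique. By Cramer's rule,
$\Delta(t)z(t)$ is also affine in each $t_k$. Interpolating from $\{-1,1\}^d$
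shows that $z(t)$ is a convex combination of vertices of $R$. Thus
\begin{equation}\label{eq:inside}
z(t)\in R\qquad\text{for all }t\in[-1,1]^d.
\end{equation}

By (\ref{eq:angle}), Lemma~\ref{lem:minors} applies to the vectors
$\nabla y_k\pm\frac12\nabla x_k$, with $\gamma=\theta/2$. It yields indices
$i,j$ and values $t_k=\pm\frac12$ for $k\ne i,j$. Let $H$ be the test plane with
equations $y_k=t_kx_k$, $k\neq i,j$. As $\Delta\ne0$ at $t_i=t_j=0$, the
functions $y_i,y_j$ are coordinates on $H$. On $H$ we can write
$$
x_i=\xi_i+ay_i+by_j,\qquad x_j=\xi_j+b'y_i+a'y_j.
$$
By (\ref{eq:inside}), we have $H\cap W_i\cap W_j\subseteq R$, and the origin
$y_i=y_j=0$ lies in $R$. The functions $x_k$ are positive on $R$, since opposite
facets are disjoint. In particular $\xi_i,\xi_j>0$.

As a function of $(t_i,t_j)$, the determinant $\Delta$ is a constant multiple of
$$
\delta(t_i,t_j)=1-at_i-a't_j+(aa'-bb')t_it_j.
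$$
The four values $\delta(\pm1,\pm1)$ are positive with mean $1$. It follows that
$|a|$, $|a'|$ and $|aa'-bb'|$ are at most $1$, and that
$\delta(\pm\frac12,\pm\frac12)\geq\frac14$. Moreover
$$
\delta(\tfrac12,\tfrac12)\,\delta(-\tfrac12,-\tfrac12)-
\delta(\tfrac12,-\tfrac12)\,\delta(-\tfrac12,\tfrac12)=-bb'.
$$
The two products are at least $1/16$, and their logarithms differ by at least
$\varepsilon$. Therefore $\varepsilon/16\leq|bb'|\leq2$.

Multiplying $x_j$ and $y_j$ by the same positive number does not change $W_j$,
its apex or its shape. It also preserves $a$, $a'$ and $bb'$. We can thus assume
$$
\sqrt{\varepsilon}/4\leq|b|=|b'|\leq\sqrt2.
$$
Give $H$ the metric $dy_i^2+dy_j^2$. The changes of coordinates from $(y_i,y_j)$
to $(x_i,y_i)$ and to $(x_j,y_j)$ have linear parts with bounded entries, and
determinants bounded away from zero. This proves (i) for $W_i$ and $W_j$.

Their apices are $p=(0,-\xi_i/b)$ and $p'=(-\xi_j/b',0)$. For $k=i,j$, the wedge
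$W_k$ contains the disc of radius $\xi_k/3$ around the origin, because $x_k$ has
gradient of length at most $\sqrt3$. The point $p$ is in $W_i$ but not in $R$,
so it is not in $W_j$. This gives $\xi_i/|b|>\xi_j/3$, and symmetrically
$\xi_j/|b'|>\xi_i/3$. Hence $\xi_i$, $\xi_j$, $|p|$ and $|p-p'|$ are within
constant factors of each other. The disc of radius $\min(\xi_i,\xi_j)/3$ around
the origin satisfies (ii).
\end{proof}

To count disjoint discs of this kind, we use the well-separated pair
decomposition of Callahan and Kosaraju.

\begin{lem}[\cite{CK}]\label{lem:wspd}
For any set $V$ of $m$ points in the Euclidean plane, there are $O(m)$ pairs
$\{V',V''\}$ of disjoint subsets of $V$ with the following properties. The
diameters of $V'$ and $V''$ are at most the distance between them. Any two
distinct points of $V$ lie one in $V'$ and the other in $V''$ for some pair.
\end{lem}

\begin{quote}
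\textbf{Theorem~\ref{blockthm}}~
\emph{A generic family of $n$ $\theta$-wide polyhedra has $O(n^{d-1})$ blocks.}
\end{quote}
\begin{proof}
By Lemma~\ref{lem:cube}, we need only count cubes. It is enough to show that
Lemma~\ref{lem:disc} assigns $O(n)$ cubes to any one test plane $H$.

Choose a maximal set $\mathcal N$ of shapes on $H$ at mutual distances at least
$1$. Assign each cube to some $\nu\in\mathcal N$ within distance $1$ of its
metric. Then (i) and (ii) hold for $\nu$, with other constants. Let $C$ be the
new constant in (i), and let $V_\nu$ be the set of apices of the wedges whose
shape is within distance $C$ of $\nu$. Each wedge contributes to $O(1)$ of these
sets, so
$$
\sum_{\nu\in\mathcal N}|V_\nu|=O(n).
$$

Apply Lemma~\ref{lem:wspd} to $V_\nu$, in a metric representing $\nu$. Take a
pair $\{V',V''\}$ at distance $\ell$, and consider the cubes assigned to $\nu$
with one apex in $V'$ and the other in $V''$. They satisfy
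$\ell\leq|p-p'|\leq3\ell$. So they contain discs of radius $\Omega(\ell)$ with
centers in a common disc of radius $O(\ell)$. Since blocks are disjoint, there
are $O(1)$ such cubes. Thus $O(|V_\nu|)$ cubes are assigned to $\nu$, and $O(n)$
to $H$.
\end{proof}

All the parts of the main theorem are now in place.
\begin{quote}
\textbf{Theorem~\ref{mainthm}}~
\emph{The union of $n$ $\theta$-wide polyhedra has $O(n^{d-1}\log^2 n)$ vertices
and $O(n^{d-1}\log n)$ holes. In general position, it has $O(n^{d-1}\log^2 n)$
faces of all dimensions.}
\end{quote}
\begin{proof}
The perturbation of Lemma~\ref{lem:perturb} does not change facet normals, so it
gives a generic family of $\theta$-wide polyhedra. Theorem~\ref{blockthm}
applies to all its subfamilies, and Theorem~\ref{redthm} bounds the vertices and
holes. The last statement follows from Lemma~\ref{lem:faces}.
\end{proof}

\section{Application to fat polytopes}\label{fat}
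We pass from wide to fat polyhedra by a covering argument.

\begin{lem}\label{lem:cover}
There is $\theta>0$, depending only on $d$, $c$ and $\rho$, such that every
$\rho$-fat polyhedron $K$ is covered by the interiors of $O(1)$ simplices
$\sigma$ for which $K\cap\sigma$ is full-dimensional and $\theta$-wide.
\end{lem}
\begin{proof}
We may assume that $K$ contains the unit ball around the origin and has diameter
at most $\rho$. Take a regular simplex of diameter $1$. Rotate it so that each
of its outer normals forms an angle of at least $\eta$ with the opposite of each
outer normal of $K$. A random rotation does this with positive probability, if
$\eta$ is small in terms of $d$ and $c$. Cover $K$ by the interiors of $O(1)$
translates $\sigma$ of this simplex, each interior meeting $K$.

Two facets of $K\cap\sigma$ which come from $\sigma$ bound a wedge of angle
$\arccos(1/d)$. If one comes from $\sigma$ and one from $K$, the angle is at
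least $\eta$. Suppose both come from $K$, with outer unit normals $a,a'$, and
take points $z,z'$ on them in $\sigma$. Then $a\cdot z\geq1$ and
$a'\cdot z\geq a'\cdot z'-1\geq0$. Since $|z|\leq\rho$, we get
$|a+a'|\geq1/\rho$. The angle between $a$ and $-a'$ is therefore at least
$1/\rho$.
\end{proof}

\begin{quote}
\textbf{Theorem~\ref{fatthm}}~
\emph{The bounds of Theorem~\ref{mainthm} hold for $n$ $\rho$-fat polyhedra.
There are $n$ congruent cubes whose union has $\Omega(n^{d-1})$ vertices and
holes.}
\end{quote}
\begin{proof}
Replace each $K_i$ by the sets $K_i\cap\sigma$ of Lemma~\ref{lem:cover}. This
gives $O(n)$ wide polyhedra with at most $c+d+1$ facets each, and with the same
union. Near any of its points, $K_i$ agrees with one of these sets, so every
vertex remains a vertex. Theorem~\ref{mainthm} bounds the vertices and holes,
and Lemma~\ref{lem:faces}, applied to the original family, bounds the faces.

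For the lower bound, write $z_1,\ldots,z_d$ for the coordinates. Take the
half-space $\{z_d\leq\frac14\}$ and the right-angled wedges
$$
\{z_d\geq|z_i-m|\},\qquad i=1,\ldots,d-1,\quad m=0,\ldots,N.
$$
Above $[0,N]^{d-1}$, the complement of their union is given by
$$
\tfrac14<z_d<\min_{i<d}\operatorname{dist}(z_i,\mathbb Z).
$$
It consists of $N^{d-1}$ open pyramids with disjoint closures. The half-space
and the wedges can be replaced by large congruent cubes which agree with them on
$[0,N]^{d-1}\times[0,1]$. We get $(d-1)(N+1)+1$ cubes, each pyramid is a hole of
their union, and its top is a vertex.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Survey}
P.~K. Agarwal, J.~Pach, and M.~Sharir.
State of the union (of geometric objects).
In \emph{Surveys on Discrete and Computational Geometry}, Contemp. Math. 453,
pages 9--48, 2008.

\bibitem{ACDG}
B.~Aronov, O.~Cheong, M.~G. Dobbins, and X.~Goaoc.
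The number of holes in the union of translates of a convex set in three
dimensions. arXiv:1502.01779, 2015.

\bibitem{ABES}
B.~Aronov, M.~de Berg, E.~Ezra, and M.~Sharir.
Improved bounds for the union of locally fat objects in the plane.
\emph{SIAM J. Comput.}, 43:543--572, 2014.

\bibitem{AEKS}
B.~Aronov, A.~Efrat, V.~Koltun, and M.~Sharir.
On the union of $\kappa$-round objects in three and four dimensions.
\emph{Discrete Comput. Geom.}, 36:511--526, 2006.

\bibitem{APS}
B.~Aronov, M.~Pellegrini, and M.~Sharir.
On the zone of a surface in a hyperplane arrangement.
\emph{Discrete Comput. Geom.}, 9:177--186, 1993.

\bibitem{AS}
B.~Aronov and M.~Sharir.
Castles in the air revisited.
\emph{Discrete Comput. Geom.}, 12:119--150, 1994.

\bibitem{BB}
M.~Bestvina and N.~Brady.
Morse theory and finiteness properties of groups.
\emph{Invent. Math.}, 129:445--470, 1997.

\bibitem{BSTY}
J.-D. Boissonnat, M.~Sharir, B.~Tagansky, and M.~Yvinec.
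Voronoi diagrams in higher dimensions under certain polyhedral distance
functions. \emph{Discrete Comput. Geom.}, 19:485--519, 1998.

\bibitem{CK}
P.~B. Callahan and S.~R. Kosaraju.
A decomposition of multidimensional point sets with applications to
$k$-nearest-neighbors and $n$-body potential fields.
\emph{J. ACM}, 42:67--90, 1995.

\bibitem{ES}
E.~Ezra and M.~Sharir.
On the union of fat tetrahedra in three dimensions.
\emph{J. ACM}, 57(1), Article 2, 2009.

\bibitem{FW}
K.~Fukuda and C.~Weibel.
A linear equation for Minkowski sums of polytopes relatively in general
position. \emph{European J. Combin.}, 31:565--573, 2010.

\bibitem{MP}
M.~Masuda and T.~E. Panov.
Semifree circle actions, Bott towers and quasitoric manifolds.
\emph{Sb. Math.}, 199:1201--1223, 2008.

\bibitem{MPSSW}
J.~Matou\v{s}ek, J.~Pach, M.~Sharir, S.~Sifrony, and E.~Welzl.
Fat triangles determine linearly many holes.
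\emph{SIAM J. Comput.}, 23:154--169, 1994.

\bibitem{PSS}
J.~Pach, I.~Safruti, and M.~Sharir.
The union of congruent cubes in three dimensions.
\emph{Discrete Comput. Geom.}, 30:133--160, 2003.
\end{thebibliography}
\end{document}
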